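\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Ch}{\widehat{\mathbb{C}}}
\newcommand{\Sp}{\mathbb{S}^{2}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\Om}{\Omega_{\max}}
\newcommand{\Dm}{D_{\max}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\gm}{\mathsf{n}}

\begin{document}

\title{Harmonic curvature images}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the convex body of maximal affine surface area inside an arbitrary convex polytope in $\R^3$. It is the curvature image of a star-shaped set bounded by a harmonic surface, and its boundary is parametrized by dilogarithms. For the unit cube, where the question was raised by B\'ar\'any, the maximum is $3\pi/(2\sqrt G)$, with $G$ Catalan's constant. The proof rests on a sharp inequality between affine surface area and volumes of ideal hyperbolic tetrahedra. This inequality also yields a dual formula for the maximal affine surface area inside every convex body in $\R^3$.
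\end{abstract}

\maketitle

\section{Introduction}
We work in three-dimensional Euclidean space. Write $\Omega$ for affine surface area, and for a convex body $C$ put
\[\Om(C)=\sup\{\Omega(L): L\subseteq C \textrm{ is a convex body}\}.\]
We find the maximizing body whenever $C$ is a polytope, and we express $\Om(C)$, for every $C$, through volumes in hyperbolic space.

In the plane the problem was solved by B\'ar\'any \cite{Barany97}; see also \cite{BP}. The maximizer is unique, and in a polygon it is bounded by parabolic arcs. It is the limit shape of the convex lattice polygons in $C$ and of random points in convex position \cite{Barany97,Barany99}. In his ICM address, B\'ar\'any called it a mystery which convex subset of the unit cube in $\R^3$ has maximal affine surface area \cite[Section 2]{BaranyICM}. Since then, Sheng, Trudinger and Wang \cite{STW} have studied the regularity of maximizers in $\R^3$, and Giladi, Huang, Sch\"utt and Werner \cite{GHSW} have estimated $\Om$ in terms of volume in all dimensions. The determination of the maximizer in dimensions three and higher is recorded as open in \cite{EW}.

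Our starting point is the relation of this problem to Petty's curvature image, which is recalled by Ivaki in \cite{Ivaki}. If $K\subset\R^n$ has its Santal\'o point at the origin, its curvature image $\Lambda K$ has curvature function proportional to $h_K^{-n-1}$, the $(n+1)$st power of the radial function of the polar body $K^\ast$. H\"older's inequality gives
\begin{equation}\label{petty}
\Omega(L)^{n+1}\leq n^{n+1}V_1(L,K)^nV(K^\ast),
\end{equation}
with equality for $L=\Lambda K$; see \cite[Section 10.5]{Schneider}. The mixed volume $V_1(L,K)$ increases with $L$, so no convex subset of $\Lambda K$ has larger affine surface area. Schneider \cite{Schneider14} showed that proper subsets have strictly smaller affine surface area. If $n=2$ and $K$ is a polygon, then $V_1(L,K)$ is a positive combination of finitely many values of $h_L$. Hence $\Lambda K$ remains maximal inside a circumscribed polygon. For $n=3$ the mixed volume is quadratic in $h_L$, and this argument is no longer available.

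We therefore look for a sharp replacement of \eqref{petty} in $\R^3$ that involves only finitely many values of $h_L$. The polygon $\partial K^\ast$ will be replaced by a harmonic surface with logarithmic ends.

A \emph{system} is a tuple $v=(v_0,\dots,v_N)$ of vectors in $\R^3$ with sum zero. It is \emph{regular} if the vectors are nonzero, have pairwise different directions $v_i/|v_i|$, and span $\R^3$. A \emph{configuration} is a tuple $p=(p_1,\dots,p_N)$ of distinct complex numbers, and we always put $p_0=\infty\in\Ch$. Let
\[D(z)=\operatorname{Im}\operatorname{Li}_2(z)+\log|z|\arg(1-z)\]
be the Bloch--Wigner dilogarithm. Then $D(a,b,c):=D\big(\frac{c-a}{b-a}\big)$ is the signed volume of the ideal hyperbolic tetrahedron with vertices $a,b,c,\infty$. Define
\begin{align*}
\V(v,p)&=\sum_{1\leq i<j<k\leq N}\det(v_i,v_j,v_k)\,D(p_i,p_j,p_k),\\
x(z)&=\sum_{1\leq i<j\leq N}D(p_i,p_j,z)\,v_i\times v_j,\qquad
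\nu(z)=-\sum_{i=1}^Nv_i\log|z-p_i|.
\end{align*}
We call $p$ \emph{admissible} for a regular system $v$ if $\V(v,p)>0$ and there is a positive semidefinite $N\times N$ matrix $M$ such that
\begin{equation}\label{matrix}
M_{ij}=\log|p_i-p_j|\quad(i\neq j),\qquad \sum_{j=1}^NM_{ij}v_j=o\quad(1\leq i\leq N).
\end{equation}

\begin{theorem}\label{main}
In $\R^3$ we have the following.
\begin{enumerate}
\item Every regular system $v$ has an admissible configuration $p$, unique up to rotations and translations of $\CC$. The corresponding map $x$ is a homeomorphism of $\Ch$ onto the boundary of a strictly convex body $\Lambda v$ of class $C^1$. The outer normal at $x(p_i)$ has the direction of $v_i$. At every other point $x(z)$ the boundary is real analytic, with outer normal $\nu/|\nu|$ and Gauss curvature $|\nu|^{-4}$. Moreover, $\Omega(\Lambda v)=3\pi\V(v,p)$.
\item For every system $v$, every configuration $p$ and every convex body $L$,
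\begin{equation}\label{ineq}
3\,\V(v,p)\,\Omega(L)^2\leq\pi^2\Big(\sum_{i=0}^Nh_L(v_i)\Big)^3.
\end{equation}
If $v$ is regular and $p$ is admissible, equality holds if and only if $L$ is homothetic to $\Lambda v$.
\item Every polytope $P$ contains exactly one convex body of maximal affine surface area. It is a translate of $\Lambda v$ for a regular system $v$ of outer facet normals of $P$, and it touches the corresponding facets. Conversely, for every regular system $v$, the body $\Lambda v$ is the maximizer in its circumscribed polytope with outer normals $v_0,\dots,v_N$.
\item For every convex body $C$,
\[\Om(C)^2=\frac{\pi^2}{3}\,\inf\left\{\frac{\big(\sum_ih_C(v_i)\big)^3}{\V(v,p)}:\ \V(v,p)>0\right\},\]
where $v$ and $p$ range over systems and configurations of all sizes. The infimum is attained if $C$ is a polytope.
\end{enumerate}
\end{theorem}

Let $G=D(\ii)=0.9159\ldots$ be Catalan's constant, and let $\Dm=D(e^{\pi\ii/3})=1.0149\ldots$ be the volume of the regular ideal tetrahedron.

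\begin{corollary}\label{examples}
For cubes and cones we obtain the following.
\begin{enumerate}
\item $\Om([0,1]^3)=3\pi/(2\sqrt G)=4.9238\ldots$. The boundary of the unique maximizer consists of the points
\[\big(X(b,c,a),\,X(c,a,b),\,X(a,b,c)\big),\qquad (a,b,c)\in\Sp,\]
where $X(0,0,-1)=0$ and otherwise
\[X(a,b,c)=\frac1{4G}\sum_{k=0}^3D\Big(\frac{1-\ii^kz}{1-\ii}\Big),\qquad z=\frac{a+\ii b}{1+c}.\]
\item If $C$ is the convex hull of a planar convex body and a point outside its plane, then
\begin{equation}\label{reverse}
\Om(C)^2\geq\frac{2\pi^2}{\Dm}\,V(C),
\end{equation}
with equality for tetrahedra.
\end{enumerate}
\end{corollary}

\begin{remark}
The surface $\nu$ bounds an unbounded star-shaped set of volume $\pi\V(v,p)$, and the curvature function of $\Lambda v$ is the fourth power of the radial function of this set. Thus, up to scale, $\Lambda v$ arises in the same way as Lutwak's curvature image of a star body \cite{Lutwak91}. Its curvature function is unbounded. Hence the maximizer in a three-dimensional polytope is never the curvature image of a convex body.
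\end{remark}

The representation of affine maximal surfaces by harmonic conormals and Lelieuvre's formula is classical; see Calabi \cite{Calabi82,Calabi90}, who also proved that their second variation is negative. Sums such as $\V$ occur in Goncharov's evaluation of the Chow dilogarithm \cite{Goncharov}. Our proof of convexity adapts the nodal domain argument of Courant and Cheng \cite{Cheng}. Condition \eqref{matrix} and the transversality argument in Section \ref{existence} are modeled on Colin de Verdi\`ere matrices and their null space representations \cite{CdV,Lovasz}. We also use Aleksandrov's mapping method and the Hadwiger--Ohmann cut from the proof of the Brunn--Minkowski inequality.

\section{Background and notation}
Convex bodies, including polytopes, are compact and have interior points, and homotheties have positive ratio. The support function of $L$ is $h_L(u)=\max_{y\in L}\langle y,u\rangle$ for $u\in\R^3$. Its width function is $w_L(u)=h_L(u)+h_L(-u)$, and its volume is $V(L)$.

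Let $\kappa$ be the generalized Gauss curvature of $\partial L$, and let $f_L$ be the density of the absolutely continuous part of the surface area measure $S_L$. Then
\[\Omega(L)=\int_{\partial L}\kappa^{1/4}d\mathcal H^2=\int_{\Sp}f_L^{3/4}d\sigma,\]
and $\Omega(AL)=|\det A|^{1/2}\Omega(L)$ for invertible linear maps $A$; see \cite{Hug} and \cite[Section 10.5]{Schneider}.

Every convex body $L$ is a Hausdorff limit of bodies $L_j$ such that
\begin{equation}\label{approx}
L_j\textrm{ is of class }C^\infty_+,\qquad \Omega(L_j)\geq\Omega(L).
\end{equation}
Indeed, convolve $S_L$ with the heat kernel of $\Sp$ and solve the Minkowski problem. The solutions are of class $C^\infty_+$ by \cite{CY}, suitable translates converge to $L$, and the inequality follows from Jensen's inequality.

Write points of $\R^3$ as $(y',t)\in\R^2\times\R$, and let
\[H_L(u',t)=\max\{\langle y',u'\rangle:(y',t)\in L\}\]
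be the support function of the slice at height $t$. Suppose $L$ is of class $C^\infty_+$. Put $e_\vartheta=(\cos\vartheta,\sin\vartheta)$ and $h(\vartheta,t)=H_L(e_\vartheta,t)$. Apart from two points, $\partial L$ is parametrized by $Y=(he_\vartheta+h_\vartheta e_{\vartheta+\pi/2},t)$, with outer normal vector $Z=(e_\vartheta,-h_t)$. We have
\[\langle dY,dZ\rangle=(h+h_{\vartheta\vartheta})\,d\vartheta^2-h_{tt}\,dt^2,\qquad |Y_\vartheta\times Y_t|=(h+h_{\vartheta\vartheta})|Z|.\]
Consequently,
\begin{equation}\label{slices}
\kappa^{1/4}d\mathcal H^2=(h+h_{\vartheta\vartheta})^{3/4}(-h_{tt})^{1/4}\,d\vartheta\,dt.
\end{equation}

We use the following properties of $D$; see \cite{Zagier}. It is continuous on $\Ch$, vanishes at $0,1,\infty$, and is real analytic elsewhere, with
\[dD=\log|z|\,d\arg(1-z)-\log|1-z|\,d\arg z.\]
Moreover, $D(\bar z)=-D(z)$, $|D|\leq\Dm$, and $D(a,b,c)$ is alternating in its three arguments. With $l_{ab}=\log|a-b|$ and $\theta_{ab}=\arg(a-b)$, it follows that
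\begin{equation}\label{dD}
dD(a,b,c)=(l_{bc}-l_{ca})\,d\theta_{ab}+(l_{ca}-l_{ab})\,d\theta_{bc}+(l_{ab}-l_{bc})\,d\theta_{ca}.
\end{equation}
For a configuration we write $l_{ij}$ and $\theta_{ij}$, and we put $\Sigma=\Ch\setminus\{p_0,\dots,p_N\}$. Note that $\V(v,\cdot)$ is invariant under $z\mapsto az+c$, $a\neq0$, and changes sign under complex conjugation.

Finally, $\ast$ is the Hodge star on one-forms. Thus $\ast d\phi=\phi_s\,dt-\phi_t\,ds$ for $z=s+\ii t$, and $\ast d\log|z|=d\arg z$.

\section{Harmonic curvature images}
For every system and configuration, $x$ is continuous on $\Ch$ and $x(p_0)=o$. The identity
\[(a\times b)\otimes c+(b\times c)\otimes a+(c\times a)\otimes b=\det(a,b,c)\operatorname{Id}\]
gives
\begin{equation}\label{john}
\sum_{i=0}^Nx(p_i)\otimes v_i=\V(v,p)\operatorname{Id}.
\end{equation}

\begin{definition}
Let $v$ be regular. For a configuration $p$ put
\[b_i=\sum_{1\leq j\leq N,\ j\neq i}l_{ij}v_j\qquad(1\leq i\leq N).\]
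We call $p$ \emph{balanced} if $b_i\in\R v_i$ for all $i$. Equivalently, there is a matrix $M$, necessarily unique, that satisfies \eqref{matrix}. No sign condition is imposed on $M$.
\end{definition}

Suppose $p$ is balanced. By \eqref{dD},
\[dx=\sum_{j=1}^N(-\nu-b_j)\times v_j\,d\arg(z-p_j).\]
Since $b_j\times v_j=o$, we obtain Lelieuvre's formula
\begin{equation}\label{lelieuvre}
dx=\nu\times\ast d\nu\quad\textrm{on }\Sigma.
\end{equation}
Choose the local coordinates $\zeta_0=1/z$ at $p_0$ and $\zeta_i=e^{-M_{ii}}(z-p_i)$ at $p_i$, $i\geq1$. For $\xi\in\R^N$ put
\[\phi_\xi=-\sum_{i=1}^N\xi_i\log|z-p_i|,\qquad \xi_0=-\sum_{i=1}^N\xi_i,\qquad (M\xi)_0=0.\]
For $0\leq i\leq N$, we have near $p_i$
\begin{equation}\label{expansion}
\phi_\xi=-\xi_i\log|\zeta_i|-(M\xi)_i+O(|\zeta_i|),\qquad \nu=-v_i\log|\zeta_i|+O(|\zeta_i|),
\end{equation}
and the remainders are harmonic across $p_i$. We regard $\phi_\xi$ as a continuous map from $\Ch$ to $[-\infty,\infty]$.

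\begin{lemma}\label{nodal}
Suppose $p$ is balanced and $M$ is positive semidefinite. If $0\neq\eta\in\ker M$, then $d\phi_\eta\neq0$ at every zero of $\phi_\eta$ in $\Ch$. In particular, $\dim\ker M=3$.
\end{lemma}

\begin{proof}
Put $\phi=\phi_\eta$. Since $\eta_0,\dots,\eta_N$ have sum zero, $\phi$ takes both signs. We claim that $\{\phi>0\}$ is connected.

Suppose $U_1,U_2$ are two of its components. By \eqref{expansion}, $\eta_i>0$ whenever $p_i\in U_1\cup U_2$. By the maximum principle, each $U_k$ contains such a point. Hence $c_k=\sum_{p_i\in U_k}\eta_i>0$. Set
\[\psi=\phi\,\big(c_1^{-1}\mathbf 1_{U_1}-c_2^{-1}\mathbf 1_{U_2}\big).\]
Near each $p_i$ we have $\psi=-\xi_i\log|\zeta_i|+O(|\zeta_i|)$, where $\xi_0,\dots,\xi_N$ have sum zero and do not all vanish. The function $\chi=\phi_\xi-\psi$ is Lipschitz on $\Ch$ and harmonic in $U_1\cup U_2$, and $\chi(p_i)=-(M\xi)_i$.

The functions $(\phi-\varepsilon)_+\mathbf 1_{U_k}$ have compact support in $U_k$ and converge to $\phi\mathbf 1_{U_k}$ in $W^{1,1}$. Therefore $\int\langle\nabla\chi,\nabla\psi\rangle=0$, and Green's formula gives
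\[\int_{\Ch}|\nabla\chi|^2=\int_{\Ch}\langle\nabla\chi,\nabla\phi_\xi\rangle=2\pi\sum_{i=0}^N\xi_i\chi(p_i)=-2\pi\langle M\xi,\xi\rangle\leq0.\]
So $\chi$ is constant. Then $\phi_\xi$ is constant on the open set $\{\phi<0\}$, which forces $\xi=0$, a contradiction. This proves the claim. Likewise, $\{\phi<0\}$ is connected.

At a critical zero of the nonconstant harmonic function $\phi$, at least four sectors of alternating sign would meet. Joining two positive sectors by an arc in $\{\phi>0\}$ would produce a Jordan curve that separates two negative sectors. This contradicts the connectedness of $\{\phi<0\}$.

It follows that $\eta\mapsto(\phi_\eta(z),d\phi_\eta(z))$ is injective on $\ker M$ for $z\in\Sigma$, so $\dim\ker M\leq3$. The vectors $(\langle v_i,e\rangle)_{i=1}^N$, $e\in\R^3$, form a three-dimensional subspace of $\ker M$.
\end{proof}

\begin{lemma}\label{convex}
Suppose $p$ is balanced and $M$ is positive semidefinite. Then $\V(v,p)\neq0$, so one of $p,\bar p$ is admissible. If $p$ is admissible, then $x$ parametrizes the boundary of a convex body $K=\Lambda(v,p)$ with the properties listed for $\Lambda v$ in Theorem \ref{main}(1), and
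\begin{equation}\label{values}
\Omega(K)=3\pi\V(v,p),\qquad \sum_{i=0}^Nh_K(v_i)=3\V(v,p).
\end{equation}
\end{lemma}

\begin{proof}
Put $J=\det(\nu,\nu_s,\nu_t)$. Lemma \ref{nodal} applies to $\langle\nu,e\rangle$ for every $e\neq o$. Hence $J$ does not vanish on $\Sigma$, and so it has constant sign. By \eqref{lelieuvre},
\begin{equation}\label{forms}
\langle dx,\nu\rangle=0,\qquad \langle dx,d\nu\rangle=J|dz|^2,\qquad x_s\times x_t=J\nu.
\end{equation}
Since $\nu$ is harmonic, $d\langle x,\ast d\nu\rangle=2J\,ds\wedge dt$. Stokes' theorem, \eqref{expansion} and \eqref{john} yield
\begin{equation}\label{intJ}
\int_\Sigma J\,ds\,dt=\pi\sum_{i=0}^N\langle x(p_i),v_i\rangle=3\pi\V(v,p).
\end{equation}
Thus $\V(v,p)\neq0$. From now on let $p$ be admissible, so that $J>0$.

The map $\gm=\nu/|\nu|$ is an orientation-preserving local diffeomorphism on $\Sigma$. It extends continuously by $\gm(p_i)=v_i/|v_i|$. Let $q$ be the component of $\nu$ orthogonal to $v_i$. It vanishes at $p_i$, and by Lemma \ref{nodal} it is a smooth local coordinate there. After central projection onto the tangent plane of $\Sp$ at $\gm(p_i)$, the map $\gm$ becomes
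\[q\mapsto q/\tau(q),\qquad \tau=-|v_i|\log|\zeta_i|+\textrm{a smooth function}.\]
Near $q=0$ the function $\tau$ is positive and decreases along rays, so this map is injective there. Hence $\gm:\Ch\to\Sp$ is a local homeomorphism everywhere. It is therefore a covering, and so a homeomorphism.

Let $h$ be the positively homogeneous extension of $u\mapsto\langle x(\gm^{-1}(u)),u\rangle$. By \eqref{forms}, away from the rays spanned by the $v_i$ we have $\nabla h(u)=x(\gm^{-1}(u/|u|))$, and $\nabla^2h(u)$ is positive definite on $u^\perp$. Thus $h$ is convex on every line that misses these rays. By continuity $h$ is convex, so it is the support function of a compact convex set $K$. This set has interior points, because its boundary contains a positively curved surface.

Since $\nabla h$ extends continuously to $\R^3\setminus\{o\}$, the function $h$ is differentiable there. So $K$ is strictly convex, and $x(z)$ is its boundary point with outer normal $\gm(z)$. A boundary point with two normals would have an arc of normals, which is impossible because $x$ is an immersion on $\Sigma$. Hence $x$ is injective and $\partial K$ is of class $C^1$.

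Finally, \eqref{forms} gives $\kappa=|\nu|^{-4}$ and $\kappa^{1/4}d\mathcal H^2=J\,ds\,dt$. Now \eqref{values} follows from \eqref{intJ}.
\end{proof}

\section{The sharp inequality}
In this section we prove Theorem \ref{main}(2), with $\Lambda(v,p)$ in place of $\Lambda v$. We abbreviate
\[\mathcal S(L,v)=\sum_{i=0}^Nh_L(v_i).\]
This quantity is nonnegative and invariant under translations of $L$, and it is positive if $v$ is regular. We begin with balanced configurations, for which the surface $x$ need not be convex.

\begin{lemma}\label{balanced}
Inequality \eqref{ineq} holds if $v$ is regular and $p$ is balanced. If $p$ is admissible, equality holds if and only if $L$ is homothetic to $\Lambda(v,p)$.
\end{lemma}

\begin{proof}
We may assume $\V=\V(v,p)>0$. Let $e$ be a unit vector parallel to none of the $v_i$, and rotate so that $e=e_3$. Write $v_i=(v_i',v_i^3)$, $y=\langle x,e\rangle$ and $y_i=y(p_i)$. By \eqref{john},
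\begin{equation}\label{moments}
\sum_iy_iv_i'=o,\qquad \sum_iy_iv_i^3=\V.
\end{equation}
In particular, the range $I$ of $y$ is a nondegenerate compact interval. Let $T$ be the increasing affine map of $I$ onto $[-h_L(-e),h_L(e)]$, and let $\lambda$ be its slope. We claim that
\begin{equation}\label{claim}
\Omega(L)\leq\frac{3\pi}2\sqrt\lambda\,\sum_{i=0}^NH_L(v_i',Ty_i).
\end{equation}

The function $H_L(u',t)$ is upper semicontinuous in $(L,t)$. By \eqref{approx}, we may therefore suppose that $L$ is of class $C^\infty_+$. For the same reason, it suffices to treat increasing affine maps $T$ of $I$ into the open interval $(-h_L(-e),h_L(e))$, with $\Omega(L)$ replaced by the contribution of the heights in $T(I)$.

Put $h(\vartheta,y)=H_L(e_\vartheta,Ty)$, $R=h+h_{\vartheta\vartheta}$ and $Q=-h_{yy}$. These functions are smooth on $\mathbb S^1\times I$, and $R,Q>0$. By \eqref{slices}, we have to show that
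\begin{equation}\label{claim2}
\int_{\mathbb S^1\times I}R^{3/4}Q^{1/4}\,d\vartheta\,dy\leq\frac{3\pi}2\sum_i|v_i'|\,h(\arg v_i',y_i).
\end{equation}
Let $(c(y),Ty)$ run along the chord joining the lowest and the highest point of $L$, so that $c$ is affine. Subtracting $\langle c(y),e_\vartheta\rangle$ from $h$ changes neither $R$ and $Q$ nor, by \eqref{moments}, the right-hand side. So we may assume $h>0$.

Write $(\nu_1,\nu_2)=re_\vartheta$. On $\Sigma\cap\{r>0\}$, formula \eqref{lelieuvre} and the harmonicity of $\nu$ give
\begin{equation}\label{polar}
dy=r^2\,{\ast d\vartheta},\qquad d{\ast dr}=r\,d\vartheta\wedge\ast d\vartheta.
\end{equation}
In particular, $d\vartheta\wedge dy=r^2|\nabla\vartheta|^2ds\wedge dt$ is nonnegative. Evaluate $h$ and its derivatives at $(\vartheta(z),y(z))$, and consider the one-form
\[\alpha=h\,{\ast dr}+h_\vartheta\,r^{-1}dy+\tfrac13h_y\,r^3\,d\vartheta.\]
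By \eqref{polar}, the differentials of its three terms are
\begin{gather*}
h\,r^{-1}d\vartheta\wedge dy+h_\vartheta\,d\vartheta\wedge\ast dr+h_yr^2\,d\vartheta\wedge dr,\\
h_{\vartheta\vartheta}\,r^{-1}d\vartheta\wedge dy-h_\vartheta\,dr\wedge\ast d\vartheta,\qquad
-\tfrac13h_{yy}r^3\,d\vartheta\wedge dy+h_yr^2\,dr\wedge d\vartheta.
\end{gather*}
Adding them and using the arithmetic--geometric mean inequality, we find
\begin{equation}\label{dalpha}
d\alpha=\Big(\frac Rr+\frac{r^3Q}3\Big)d\vartheta\wedge dy\geq\frac43R^{3/4}Q^{1/4}\,d\vartheta\wedge dy.
\end{equation}

Near $p_i$, the expansion \eqref{expansion} gives $\vartheta\to\arg v_i'$, $d\vartheta=O(1)$,
\[r=-|v_i'|\log|\zeta_i|+O(1),\qquad dr=-|v_i'|\,d\log|\zeta_i|+O(1).\]
Hence the counterclockwise integral of $\alpha$ over $|\zeta_i|=\delta$ tends to $-2\pi|v_i'|h(\arg v_i',y_i)$ as $\delta\to0$. Let $\chi$ be smooth and nondecreasing, with $\chi=0$ on $[0,1]$ and $\chi=1$ on $[2,\infty)$. Put $\chi_\varepsilon=\chi(r/\varepsilon)$. By Stokes' theorem,
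\begin{equation}\label{stokes}
\int_\Sigma\chi_\varepsilon\,d\alpha+\int_\Sigma d\chi_\varepsilon\wedge\alpha=2\pi\sum_i|v_i'|\,h(\arg v_i',y_i).
\end{equation}
This identity also holds for $h\equiv1$. In that case the second integral is nonnegative, so $r|\nabla\vartheta|^2$ is integrable on $\{r>0\}$.

For our function $h$, which has a positive minimum, the Cauchy--Schwarz inequality gives a constant $c_1$ such that
\[dr\wedge\alpha\geq-c_1r^2|\nabla\vartheta|^2ds\wedge dt\quad\textrm{on }\{0<r\leq1\}.\]
So the second integral in \eqref{stokes} is at least $-c_2\int_{\{0<r<2\varepsilon\}}r|\nabla\vartheta|^2$, which tends to zero with $\varepsilon$. We conclude that
\begin{equation}\label{upper}
\int_{\Sigma\cap\{r>0\}}d\alpha\leq2\pi\sum_i|v_i'|\,h(\arg v_i',y_i).
\end{equation}

Almost every point of $I$ is a regular value of $y$ different from all $y_i$. The corresponding level set contains a closed curve in $\Sigma$. On this curve $r>0$ by \eqref{lelieuvre}, and $\vartheta$ has nonzero derivative along it by \eqref{polar}. Therefore the image of $(\vartheta,y)$ has full measure in $\mathbb S^1\times I$. Now \eqref{claim2} follows from \eqref{dalpha}, \eqref{upper} and the area formula. This proves \eqref{claim}.

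Return to an arbitrary convex body $L$. For each $i$,
\begin{equation}\label{contact}
h_L(v_i)\geq H_L(v_i',Ty_i)+v_i^3\,Ty_i.
\end{equation}
Summing and using \eqref{moments} and \eqref{claim}, we obtain
\begin{equation}\label{amgm}
\mathcal S(L,v)\geq\frac{2\Omega(L)}{3\pi\sqrt\lambda}+\lambda\V\geq3\Big(\frac{\Omega(L)^2\V}{9\pi^2}\Big)^{1/3},
\end{equation}
which is \eqref{ineq}.

Let $p$ be admissible and $K=\Lambda(v,p)$. By \eqref{values}, equality holds for the homothets of $K$. Conversely, suppose equality holds for $L$. Then $\Omega(L)>0$, and after scaling $\Omega(L)=\Omega(K)=3\pi\V$. Equality in \eqref{amgm} forces $\lambda=1$, that is, $w_L(e)=w_K(e)$. This holds for all but finitely many $e$, so $L-L=K-K$. It follows that $L$ is strictly convex. Let $a$ be its unique boundary point with outer normal $v_0$. Since $y_0=0$, equality in \eqref{contact} for $i=0$ gives
\[\langle a,e\rangle=T(0)=h_L(e)-h_K(e).\]
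The point $a$ does not depend on $e$, so $L=K+a$.
\end{proof}

Next we show that maximizing $\V$ produces a balanced configuration. Let $U\subset\CC^{N-2}$ be the open set of configurations with $p_1=0$ and $p_2=1$.

\begin{lemma}\label{levi}
Let $v$ be regular. Suppose that $U_B=\{p\in U:\V(v,p)\geq B\}$ is compact for some $B<\sup_U\V(v,\cdot)$. Then the supremum of $\V(v,\cdot)$ over all configurations is attained at a balanced one.
\end{lemma}

\begin{proof}
On the $2N$-dimensional space $\bigoplus_{i=1}^N\R^3/\R v_i$ consider the symplectic form
\[\omega(a,a')=\sum_{i=1}^N\det(v_i,a_i,a_i').\]
The constant tuples form a three-dimensional subspace $F$, on which $\omega(c,c')=-\det(v_0,c,c')$. Let $F^\omega$ be its $\omega$-orthogonal complement. Then $F\cap F^\omega$ is spanned by the constant tuple $v_0$, and $E=F^\omega/(F\cap F^\omega)$ is a symplectic space of dimension $2N-4$.

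The tuple $b=(b_1,\dots,b_N)$ lies in $F^\omega$, because $\sum_iv_i\times b_i=o$. It thus defines a smooth map $b:U\to E$ between spaces of equal real dimension. Replacing $p$ by $e^cp$, $c\in\R$, changes $b_i$ by $-c(v_0+v_i)$. Hence, if $b(p)=0$ in $E$, then a dilate of $p$ is balanced.

By \eqref{dD},
\[d\V=\sum_{i<j}\det(v_i,v_j,b_j-b_i)\,d\theta_{ij}=\sum_{i\neq j}\det(v_i,b_i,v_j)\,d\theta_{ij}.\]
For $\xi\in\CC^{N-2}$, the Cauchy--Riemann equations for $l_{ij}+\ii\theta_{ij}$ give
\[\partial_{\ii\xi}\V=\omega(b,\partial_\xi b),\qquad \partial_\xi\V=-\omega(b,\partial_{\ii\xi}b).\]
Put $\mathcal L_\xi=\partial_\xi^2+\partial_{\ii\xi}^2$. Differentiating once more, we obtain
\begin{equation}\label{leviform}
\mathcal L_\xi\V=-2\omega(\partial_\xi b,\partial_{\ii\xi}b).
\end{equation}

Let $A>0$ and $\rho=e^{A|p|^2}$. For sufficiently small $\varepsilon>0$, the function $\V+\varepsilon\rho$ attains its maximum over $U_B$ at an interior point $p^A$ with $\V(v,p^A)>\sup\V-1/A$. At this point
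\[\partial_\xi\V=-\varepsilon\partial_\xi\rho,\qquad \mathcal L_\xi\V\leq-\varepsilon\mathcal L_\xi\rho<0\quad(\xi\neq0).\]
By \eqref{leviform}, $db$ is injective at $p^A$, hence bijective. Choose $\xi$ with $\partial_\xi b=b$ at $p^A$. Then $\mathcal L_\xi\V=2\partial_\xi\V$ there, so $\mathcal L_\xi\rho\leq2\partial_\xi\rho$. With $\tau=\partial_\xi\log\rho$, this implies
\[4A|\xi|^2\leq2\tau-\tau^2\leq1.\]
Since $db$ is bounded on $U_B$, we get $b(p^A)\to0$ as $A\to\infty$. Any limit point of $p^A$ maximizes $\V$ and is a zero of $b$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(2)]
It remains to prove \eqref{ineq} in general. We use induction on $N$. For $N\leq2$ we have $\V=0$. Let $N\geq3$ and $\Omega(L)>0$. By continuity in $v$, we may assume that $v$ is regular and that no nonempty proper subfamily has sum zero. Put
\[B_0=\frac{\pi^2\mathcal S(L,v)^3}{3\,\Omega(L)^2}.\]
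We claim that $\limsup\V(v,p)\leq B_0$ along every sequence that leaves all compact subsets of $U$.

Rescale the configurations to diameter one and pass to a convergent subsequence. Some of the limit points coincide, but not all of them. Let $A\subset\{1,\dots,N\}$ be the set of all indices with one common limit, chosen so that $2\leq|A|\leq N-1$. Put $w=\sum_{i\in A}v_i\neq o$ and fix $a\in A$.

We form two smaller systems. The system $v'$ consists of $-w$, placed at $\infty$, and of the $v_i$ with $i\in A$, placed at $p_i$. The system $v''$ arises from $v$ by replacing all $v_i$ with $i\in A$ by the single vector $w$, placed at $p_a$. Call the configurations $p'$ and $p''$. If exactly two of $i,j,k$ lie in $A$, then $D(p_i,p_j,p_k)\to0$. If only $i$ lies in $A$, then $D(p_i,p_j,p_k)-D(p_a,p_j,p_k)\to0$. Hence
\[\V(v,p)=\V(v',p')+\V(v'',p'')+o(1).\]
We may assume that both terms on the right converge. Let $\beta',\beta''$ be the positive parts of their limits.

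Cut $L$ into the convex bodies $L'=L\cap\{\langle\cdot,w\rangle\geq t\}$ and $L''=L\cap\{\langle\cdot,w\rangle\leq t\}$. Since $h_{L'}(-w)+h_{L''}(w)=0$, the induction hypothesis gives
\begin{align*}
\mathcal S(L,v)&\geq\mathcal S(L',v')+\mathcal S(L'',v'')\\
&\geq(3/\pi^2)^{1/3}\big(\beta'^{1/3}\Omega(L')^{2/3}+\beta''^{1/3}\Omega(L'')^{2/3}\big).
\end{align*}
The measure $\kappa^{1/4}d\mathcal H^2$ vanishes on every plane. Thus $\Omega(L')+\Omega(L'')=\Omega(L)$, and $\Omega(L')$ takes every value in $(0,\Omega(L))$ as $t$ varies. Taking the supremum over $t$ yields $\beta'+\beta''\leq B_0$, which proves the claim.

Suppose $\sup\V(v,\cdot)>B_0$. By the claim, Lemma \ref{levi} applies with any $B$ between these two numbers. It gives a balanced configuration with $\V>B_0$, in contradiction to Lemma \ref{balanced}.
\end{proof}

\section{Existence of admissible configurations}\label{existence}
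\begin{lemma}\label{compact}
Let $v$ range over a compact set of regular systems. Then the positive semidefinite matrices $M$ that satisfy \eqref{matrix} for some configuration are uniformly bounded.
\end{lemma}

\begin{proof}
We may assume that the compact set is invariant under permutations of $v_0,\dots,v_N$. Let $p_i,p_j$ be a closest pair among $p_1,\dots,p_N$, and put $\delta=l_{ij}$. For $k\neq i,j$ we have $|l_{ik}-l_{jk}|\leq\log2$. Subtracting row $j$ from row $i$ in \eqref{matrix}, we see that
\[(M_{ii}-\delta)v_i-(M_{jj}-\delta)v_j\]
is uniformly bounded. Since $v_i$ and $v_j$ have different directions, the numbers $M_{ii}-\delta$ and $M_{jj}-\delta$ cannot both be large and positive. After interchanging $i$ and $j$ if necessary,
\begin{equation}\label{closest}
0\leq M_{ii}\leq\delta+c
\end{equation}
with a uniform constant $c$. In particular, all off-diagonal entries of $M$ are at least $-c$.

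Write $M_{km}=\langle q_k,q_m\rangle$ with $q_k\in\R^N$, and put $q_0=0$. Then $\sum_{k=0}^Nq_k\otimes v_k=0$. For $k\neq i$ let $p_k'=e^{M_{ii}}/(p_k-p_i)$, so that $p_0'=0$. For distinct $k,m\in\{0,\dots,N\}\setminus\{i\}$ we have
\[\log|p_k'-p_m'|=\langle q_k-q_i,q_m-q_i\rangle.\]
Hence the Gram matrix $M'$ of the vectors $q_k-q_i$, $k\neq i$, satisfies \eqref{matrix} for $p'$ and the relabeled system in which $v_i$ is placed at $\infty$.

By the first paragraph, the off-diagonal entries of $M'$ are bounded below. They are bounded above because $|p_k'|\leq e^c$ by \eqref{closest}. The diagonal entries are then bounded by \eqref{matrix}. So all $q_k-q_i$ are bounded. As $q_0=0$, the same holds for all $q_k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(1)]
In view of Lemma \ref{convex}, we need only prove existence and uniqueness of $p$.

\emph{Uniqueness.} Let $p,\tilde p$ be admissible for $v$. By \eqref{ineq} and \eqref{values}, both maximize $\V(v,\cdot)$. By the equality case, $\Lambda(v,p)$ and $\Lambda(v,\tilde p)$ are homothetic, and they are translates because their affine surface areas agree.

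By \eqref{forms}, the second fundamental form is conformal in both parametrizations. Thus the homeomorphism $\Phi=\tilde\gm^{-1}\circ\gm$ of $\Ch$ is holomorphic on $\Sigma$. It maps each $p_i$ to $\tilde p_i$, so $\Phi(z)=az+c$. Comparing normals and Gauss curvatures gives $\tilde\nu\circ\Phi=\nu$. On the other hand, $\tilde\nu\circ\Phi=\nu+v_0\log|a|$. Hence $|a|=1$.

Let $\mathcal R\subset\R^{3N}$ be the open set of regular systems, and let $\mathcal R'$ consist of those that have an admissible configuration. By Lemmas \ref{compact} and \ref{convex}, $\mathcal R'$ is closed in $\mathcal R$.

\emph{The set $\mathcal R'$ is open.} Normalize configurations by $p_1=0$ and $p_2>0$. For $m\in\R^N$, let $M(p,m)$ be the matrix with diagonal $m$ and off-diagonal entries $l_{ij}$. It depends on $3N-3$ real parameters. Let $\mathcal A$ be the set of triples $(v,p,m)$ such that $p$ is admissible for $v\in\mathcal R$ with matrix $M(p,m)$. Fix such a triple.

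The symmetric matrices of corank three form a submanifold of codimension six, which contains $M(p,m)$ by Lemma \ref{nodal}. Its normal space there consists of the matrices $(\langle Sv_i,v_j\rangle)_{i,j=1}^N$, where $S$ is a symmetric $3\times3$ matrix. We show that the map $(p,m)\mapsto M(p,m)$ is transversal to this submanifold.

Otherwise, some $S\neq0$ gives a normal vector orthogonal to all variations of $M$. The normalization does not restrict these variations, since $M$ is invariant under motions of $\CC$. Therefore
\[\langle Sv_i,v_i\rangle=0,\qquad \sum_{j\geq1,\ j\neq i}\frac{\langle Sv_i,v_j\rangle}{p_i-p_j}=0\qquad(1\leq i\leq N).\]
Put $\gamma(z)=\sum_{i=1}^Nv_i/(z-p_i)=-\nu_s+\ii\nu_t$. The rational function $\gamma^TS\gamma$ has no poles and vanishes at $\infty$, so it is zero. Thus the holomorphic map $[\gamma]:\Ch\to\mathbb{CP}^2$ takes its values in the conic defined by $S$.

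Its image contains the points $[v_i]$, so it does not lie in a line. Hence the conic is nondegenerate and coincides with the image. A nondegenerate real conic with one real point has infinitely many. But $[\gamma(z)]$ is not real for $z\in\Sigma$, because $J(z)\neq0$. This contradiction proves transversality.

Consequently, the nearby pairs $(p,m)$ of corank three form a manifold of dimension $3N-9$. Their matrices remain positive semidefinite. Choosing $v$ amounts to choosing a basis of the kernel, and regularity and $\V>0$ are open conditions. So $\mathcal A$ is a manifold of dimension $3N$. The projection $\mathcal A\to\R^{3N}$ is continuous and, by uniqueness, injective. By invariance of domain, its image $\mathcal R'$ is open.

\emph{The set $\mathcal R'$ is nonempty.} Let $\varepsilon=e^{2\pi\ii/N}$, and let $M^0$ be the circulant matrix with zero diagonal and off-diagonal entries $\log|\varepsilon^i-\varepsilon^j|$. Its eigenvalues are
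\[\mu_k=\sum_{j=1}^{N-1}\varepsilon^{jk}\log|1-\varepsilon^j|,\qquad 0\leq k\leq N-1.\]
Expanding $\log|1-r\varepsilon^j|$ in powers of $r$ and letting $r\uparrow1$, we find for $1\leq k\leq N-1$ that
\[\mu_k-\mu_1=\frac N2\sum_{a=0}^\infty\Big(\frac1{aN+1}+\frac1{aN+N-1}-\frac1{aN+k}-\frac1{aN+N-k}\Big).\]
Each summand is nonnegative by convexity. Choose $\rho>0$ with $N\log\rho=\mu_1-\mu_0$. Then
\[M=M^0-\mu_1\operatorname{Id}+(\log\rho)\mathbf 1\mathbf 1^T\]
is positive semidefinite. It satisfies \eqref{matrix} for $p_j=\rho\varepsilon^j$ and the regular system $v_j=(\operatorname{Re}\varepsilon^j,\operatorname{Im}\varepsilon^j,1)$, $v_0=-Ne_3$. By Lemma \ref{convex}, this system belongs to $\mathcal R'$.

For $N\geq4$, the complement of $\mathcal R$ is a closed semialgebraic set of codimension at least two. So $\mathcal R$ is connected and $\mathcal R'=\mathcal R$. For $N=3$, every regular system is a linear image of the one just constructed, and linear maps preserve \eqref{matrix}.
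\end{proof}

\section{Passing to polytopes}
\begin{proof}[Proof of Theorem \ref{main}(3)]
Let $v$ be regular, and let $K$ be homothetic to $\Lambda v$. Suppose $K\subseteq P$ and $h_K(v_i)=h_P(v_i)$ for all $i$. If $L\subseteq P$, then $\mathcal S(L,v)\leq\mathcal S(K,v)$, so $\Omega(L)\leq\Omega(K)$ by \eqref{ineq}. Equality makes $L$ a translate of $K$ with $h_L(v_i)=h_K(v_i)$ for all $i$, and hence $L=K$. Thus $K$ is the unique maximizer in $P$, and for the admissible configuration $p$,
\begin{equation}\label{formula}
\Om(P)^2=\frac{\pi^2\mathcal S(P,v)^3}{3\V(v,p)}.
\end{equation}
This proves the converse statement. It remains to find such $v$ and $K$ for a given polytope.

Let $P=\{y:\langle y,u_i\rangle\leq h_i,\ 0\leq i\leq N'\}$, where the $u_i$ are the unit facet normals and $h_i>0$. On the cone $\mathcal C=\{a\in[0,\infty)^{N'+1}:\sum a_iu_i=o\}$ define
\[W(a)=\inf\Big\{\sum_ia_ih_L(u_i):\ \Omega(L)=1\Big\}.\]
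This function is homogeneous and upper semicontinuous. If the vectors $a_iu_i$ lie in a plane, stretching $L$ perpendicularly to that plane shows that $W(a)=0$. Otherwise the nonzero ones form a regular system $v$. Parts (1) and (2) then give
\[\pi^2W(a)^3=3\V(v,p)>0,\]
where $p$ is admissible.

Let $a$ maximize $W$ on the compact set $\{a\in\mathcal C:\sum a_ih_i=1\}$. The maximum is positive, because a multiple of the vector of facet areas belongs to this set. Relabel so that $a_i>0$ exactly for $i\leq N$. Let $v$ and $p$ be as above, and put $\V=\V(v,p)$. Extend $p$ by $p_i=\gm^{-1}(u_i)$ for $i>N$. Then $\langle x(p_i),u_i\rangle=h_{\Lambda v}(u_i)$ for all $i$.

For $c\in\mathcal C$ and $t\geq0$, let $v^t$ be the system $((a_i+tc_i)u_i)_{i=0}^{N'}$. By \eqref{ineq} and the choice of $a$,
\[\V(v^t,p)\leq\frac{\pi^2}3W(a+tc)^3\leq\V\cdot\Big(1+t\sum_ic_ih_i\Big)^3,\]
with equality at $t=0$. The gradient of $\V(\cdot,p)$ with respect to the $i$th vector is $x(p_i)$. Differentiating at $t=0$, we obtain
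\[\sum_ic_ih_{\Lambda v}(u_i)\leq3\V\sum_ic_ih_i\qquad\textrm{for all }c\in\mathcal C.\]
By Farkas' lemma, a translate $K$ of $(3\V)^{-1}\Lambda v$ lies in $P$. By \eqref{values}, $\sum a_ih_K(u_i)=1=\sum a_ih_i$. Hence $h_K(u_i)=h_i$ for $i\leq N$, as required. Since $\Lambda(sv)=s^2\Lambda v$ for $s>0$, the factor $(3\V)^{-1}$ can be absorbed into $v$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(4)]
Call the right-hand side $\mathcal I(C)$. By \eqref{ineq}, $\Om(C)^2\leq\mathcal I(C)$. For polytopes, equality holds and the infimum is attained by \eqref{formula}. In general, let $o\in\operatorname{int}C$ and choose a polytope $P$ with $C\subseteq P\subseteq(1+\varepsilon)C$. Then
\[\mathcal I(C)\leq\mathcal I(P)=\Om(P)^2\leq(1+\varepsilon)^3\,\Om(C)^2,\]
and we let $\varepsilon\to0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{examples}]
(1) Take
\[v=(-e_3,e_1,e_2,-e_1,-e_2,e_3),\qquad p=(1,\ii,-1,-\ii,0).\]
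Then \eqref{matrix} holds for the matrix whose last row and column vanish and whose remaining block is circulant with first row $(1,\frac12,1,\frac12)\log2$. This block has eigenvalues $3\log2$, $\log2$, $0$, $0$. Moreover,
\[\V(v,p)=\sum_{k=0}^3D(0,\ii^k,\ii^{k+1})=4G,\]
so $p$ is admissible.

By \eqref{john}, $\Lambda v$ has width $4G$ in each coordinate direction. Hence the maximizer in $[0,1]^3$ is a translate of $(4G)^{-1}\Lambda v$. Its affine surface area is
\[(4G)^{-3/2}\cdot12\pi G=\frac{3\pi}{2\sqrt G}.\]
The third coordinate of $x$ is $\sum_kD(\ii^k,\ii^{k+1},z)=4G\,X(a,b,c)$, and its range is $[0,4G]$. In terms of $(a,b,c)\in\Sp$,
\[\nu=(\operatorname{artanh}a,\ \operatorname{artanh}b,\ \operatorname{artanh}c).\]
This map commutes with permutations of the coordinates. By uniqueness the maximizer is invariant under these permutations, which gives its other two coordinates.

(2) Since $\Om$ is monotone and homogeneous, it is continuous. By approximation and affine invariance, we may assume that $C$ has apex $e_3$ and that its base is a polygon $B\subset\R^2$ with the origin in its interior. The system in \eqref{formula} must contain the normal of the base, which we label $v_0$. Thus
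\[v_i=(w_i,h_B(w_i))\quad(1\leq i\leq N),\qquad \sum_iw_i=o,\]
where the $w_i$ are outer edge normals of $B$ in counterclockwise order. All determinants in the definition of $\V$ are then positive.

Let $F$ be the polygon with outer edge normals $w_i$ and edge lengths $|w_i|$, and write $|F|$ for its area. By Minkowski's inequality in the plane,
\[\mathcal S:=\mathcal S(C,v)=\sum_ih_B(w_i)\geq2\sqrt{|F||B|}.\]
Expand $\sum_{i<j<k}\det(v_i,v_j,v_k)$ along the last coordinate. The coefficient of $h_B(w_k)$ is the sum of $\det(w_i,w_j)$ over the pairs for which $(k,i,j)$ is cyclically ordered, and this sum equals $2|F|$. Since $V(C)=|B|/3$,
\[\V(v,p)\leq2\Dm|F|\,\mathcal S\leq\frac{\Dm\,\mathcal S^3}{6V(C)}.\]
Now \eqref{reverse} follows from \eqref{formula}. If $B$ is a triangle, then $F$ is homothetic to $B$. Moreover, a positively oriented equilateral triangle with unit sides is an admissible configuration, with $M=0$. So equality holds throughout.
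\end{proof}

\section{Questions}
\begin{enumerate}
\item We have proved \eqref{reverse} only for cones. Does it hold for every convex body in $\R^3$? By Theorem \ref{main} and Minkowski's inequality, this is equivalent to
\[\V(v,p)\leq\tfrac92\Dm V(P)^2\]
for all configurations $p$, whenever $v$ is the system of outer facet normals of a polytope $P$, weighted by the facet areas.
\item Our methods are specific to dimension three. Is there a counterpart of \eqref{ineq} in $\R^n$, $n\geq4$, that identifies the maximizer in the cube?
\end{enumerate}

\end{document}
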